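\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=27mm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\Sph}{\mathrm S_1^{d-1}}
\newcommand{\pint}{\pi_{\mathrm{int}}}
\newcommand{\tr}{\mathsf t}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ASL}{ASL}
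\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\Mean}{M}

\title{Free path lengths in subsets of quasicrystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Marklof and Str\"ombergsson showed that the free path length of the Lorentz gas has a limit law at low density when the scatterers form a regular cut-and-project set. We prove their theorem for a much larger family of configurations, including sets with continuous diffraction. It holds for almost every realisation of an \emph{arbitrary} stationary ergodic subset of a lattice, or of a quasicrystal from a number field such as the Penrose vertex set; no mixing is assumed. It also holds for every self-similar tiling whose inflation is a Pisot dilation, and for all nil-almost periodic subsets of arbitrary cut-and-project sets. The main new step is a rigidity property of horospherically invariant measures on marked lattices: if the correlations of the marks vanish on collinear configurations, then they vanish on all configurations.
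\end{abstract}

\maketitle

\section{Introduction}

\subsection{The setting}
Let $\cP\subset\R^d$, $d\ge2$, be uniformly discrete, and let $\cB^d_\rho$ be the open ball of radius $\rho$ about the origin. A particle of the Lorentz gas moves at unit speed in $\mathcal K_\rho=\R^d\setminus(\cP+\cB_\rho^d)$. If it starts at $q\in\mathcal K_\rho$ in direction $v\in\Sph$, its free path length is
\[
\tau_1(q,v;\rho)=\inf\{t>0: q+tv\notin\mathcal K_\rho\}.
\]
We ask for which $\cP$ the variable $\rho^{d-1}\tau_1$, with random $(q,v)$, converges in law in the Boltzmann-Grad limit $\rho\to0$.

Convergence is known for typical Poisson configurations \cite{BBS} and for lattices \cite{BZ,MS10}. Marklof and Str\"ombergsson \cite[Thm.~1.1]{MS14} proved it for regular cut-and-project sets with Euclidean internal space, and later obtained the limiting flight process \cite{MS24}. Finite unions of lattices are treated in \cite{PS}, and certain arithmetic subsets of lattices in \cite{EB}. Marklof and Vinogradov \cite{MV} allow a lattice to have random defects, provided that these are strongly mixing at a faster than logarithmic rate. Thus the existing results require either an explicit algebraic description of $\cP$ or quantitative independence. Our purpose is to cover the ground between these two extremes.

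\subsection{Subsets of cut-and-project sets}
Write $\R^n=\R^d\times\R^m$, with projections $\pi$ and $\pint$, and let $\cL\subset\R^n$ be an affine lattice. A \emph{strip} is a set $\R^d\times\cW$ with $\cW$ bounded, and a \emph{weight} is a function $a:\cL\to[0,1]$ supported in a strip. We measure the distance between weights by the seminorm
\[
\|a\|=\limsup_{T\to\infty}T^{-d}\sum_{y\in\cL,\ |\pi(y)|\le T}|a(y)|.
\]
A \emph{nil weight} is a weight of the form
\begin{equation}\label{nilweight}
b(y)=\chi(\pint(y))\,\phi(\Delta n_0\iota(y)).
\end{equation}
Here $\Delta$ is a lattice in a connected, simply connected nilpotent Lie group $N$, $n_0\in N$, $\iota:\R^n\to N$ is a continuous homomorphism, and $\chi\in C_c(\R^m)$ and $\phi\in C(\Delta\backslash N)$ take values in $[0,1]$.

We call $\cP$ \emph{nil-almost periodic} if it is the injective image under $\pi$ of a set $\cS\subset\cL$ with $\|1_\cS\|>0$, and if $\|1_\cS-b_i\|\to0$ for some nil weights $b_i$, where one strip contains $\cS$ and all the supports. There is no restriction on $\cL$. The case $N=\{1\}$ already contains every regular cut-and-project set.

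Next let $\K\subset\R$ be a number field with ring of integers $\cO$. Write $\K\otimes_\Q\R=\R\times\K'$, and let $y\mapsto y^*$ be the map $\K^d\to(\K')^d$ given by the remaining archimedean embeddings. We say that $\cP$ is of \emph{algebraic type} if
\begin{equation}\label{algtype}
\cP\subset\{yg_0: y\in\cO^d,\ y^*\in\cW\}
\end{equation}
for some $\K$, some bounded $\cW$, and some invertible affine map $g_0$ of $\R^d$. (Vectors are rows, and maps act on the right.) Every subset of a lattice is of algebraic type, with $\K=\Q$. So is every subset of a Penrose vertex set, with $\K=\Q(\sqrt5)$; see \cite[Secs.~2.2, 2.5]{MS14}.

Finally, a Delone set $\cP$ is \emph{linearly repetitive} if there is $C_0$ such that, for all $r\ge1$ and $x\in\R^d$, every ball of radius $C_0r$ contains a point $x'$ with $(\cP-x')\cap\cB_r^d=(\cP-x)\cap\cB_r^d$.

\subsection{The limit law for the free path length}

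\begin{thm}\label{main}
Let $\cP\subset\R^d$ be one of the following:
\begin{itemize}
\item[(a)] a nil-almost periodic set;
\item[(b)] almost any realisation of a stationary ergodic point process whose realisations are almost surely non-empty and of algebraic type;
\item[(c)] a linearly repetitive Delone set of algebraic type.
\end{itemize}
Then $\cP$ has a density $\bar n>0$, and there is a non-increasing Lipschitz function $F_\cP:[0,\infty)\to[0,1]$ with the following property. For every absolutely continuous probability measure $\Lambda$ on $\R^d\times\Sph$ and all $\xi,s_0,C>0$,
\begin{equation}\label{maineq}
\Lambda\bigl(\{(q,v): x+sq\in\mathcal K_\rho,\ \rho^{d-1}\tau_1(x+sq,v;\rho)\ge\xi\}\bigr)\to F_\cP(\xi)
\end{equation}
as $\rho\to0$, uniformly for $s\ge s_0$ and $|x|\le C\max(s,\rho^{1-d})$. With $\bar\sigma=\bar n\vol(\cB_1^{d-1})$ we have
\begin{equation}\label{bounds}
1-\bar\sigma\xi\le F_\cP(\xi)\le\frac1{1+\bar\sigma\xi}.
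\end{equation}
In case {\rm(b)}, $F_\cP$ does not depend on the realisation.
\end{thm}

Theorem 1.1 of \cite{MS14} is the case where $\cP$ is a regular cut-and-project set and $x=0$. The principal new case is (b). Apart from ergodicity it makes no assumption on the law of the vacancies, and it appears to be new even for subsets of $\Z^2$. Case (c) is deterministic and includes substitution tilings without pure point spectrum. The word ``almost'' in (b) cannot be dropped, and linear repetitivity in (c) cannot be weakened to uniform patch frequencies; see Proposition \ref{counter}.

We do not know whether (b) and (c) hold for subsets of cut-and-project sets that are not of algebraic type. Our proof also uses the average over $q$. It therefore does not extend the results for a fixed initial position in \cite[Thms.~1.2, 1.3]{MS14} and \cite{MV}.

\subsection{The limit process}
Choose $K:\Sph\to\SO(d)$ with $vK(v)=e_1$, real analytic away from $-e_1$, and put
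\[
\Phi^t=\operatorname{diag}(e^{-(d-1)t},e^t,\dots,e^t),\qquad D_\rho(v)=K(v)\Phi^{-\log\rho},\qquad \fZ_\xi=(0,\xi)\times\cB_1^{d-1}.
\]

\begin{thm}\label{process}
Let $\cP$ be as in Theorem \ref{main}, and let $(q,v)$ have law $\Lambda$. As $\rho\to0$, with $s$ and $x$ varying arbitrarily in the above range, $(\cP-x-sq)D_\rho(v)$ converges in distribution to a point process $\Xi_\cP$. Its law is $\ASL(d,\R)$-invariant and independent of $\Lambda$, $s$, $x$. Moreover, $F_\cP(\xi)$ is the probability that $\Xi_\cP$ has no point in $\fZ_\xi$.
\end{thm}

The proof shows that in case (b) only the conditional expectation of the configuration on its Host-Kra nilfactors matters. All remaining structure acts in the limit as independent deletion of points. The simplest instance is the following.

\begin{thm}\label{wm}
Let $\cP$ be a $\Z^d$-stationary, weakly mixing random subset of $\Z^d$ of density $\bar n>0$. Then almost surely \eqref{maineq} holds with
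\[
F_\cP(\xi)=\int_{\ASL(d,\Z)\backslash\ASL(d,\R)}(1-\bar n)^{\#(\Z^dg\cap\fZ_\xi)}\,d\mu(g),
\]
where $\mu$ is the invariant probability measure.
\end{thm}

\subsection{Plan of the paper}
Section \ref{secEx} contains examples. In Section \ref{secPrel} we prove an approximation lemma and split a stationary field into a nil part and a uniform part, using the structure theory of Host and Kra \cite{HK} and Ziegler \cite{Z}. Section \ref{secDyn} treats the nil part by running the strategy of \cite{MS14} in a larger group. Section \ref{secMark} shows that the uniform part is invisible in the limit. The theorems are deduced in Section \ref{secProofs}.

Section \ref{secMark} takes place on a space of marked lattices, a setting introduced in \cite{MV}. The idea of controlling correlations by uniformity norms through averages over integral unipotent matrices appears in the work of Fr\k{a}czyk and Machado \cite{FM}. They classify the $\ASL(d,\Z)$-invariant random subsets of $\Z^d$, $d\ge3$, in terms of random polynomials. The conditional laws of our marks are not known in advance to have such an invariance. Theorem \ref{rigid} supplies a substitute, which comes from excursions of $\Phi^{-t}$ into the cusp.

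\section{Examples}\label{secEx}

\subsection{Model sets}
For a regular cut-and-project set with window $\cW$, take continuous functions $\chi_i$ decreasing to the indicator of $\overline\cW$. Weyl equidistribution \cite[Prop.~3.2]{MS14} gives $\|(\chi_i-1_\cW)\circ\pint\|\to0$. Hence the set is nil-almost periodic.

More generally, let the internal space be any locally compact abelian group $H$, and denote the internal coordinate of $p$ by $p^\star$. Suppose that $\cP=\{p:p^\star\in\cW\}$ is a weak model set of maximal density \cite{BHS}. That is, $\overline\cW$ is compact and the density of $\cP$ along centred balls is $m_H(\overline\cW)>0$, for the Haar measure $m_H$ that gives the lattice covolume one. This includes all regular model sets, and the primitive points of $\Z^d$. We claim that $\cP$ is nil-almost periodic.

Let $\cW'$ be a compact neighbourhood of $\overline\cW$. Its model set $\cP'$ is a Meyer set. By \cite[Thm.~3.1]{La}, $\cP'=\pi(\cS')$ for a set $\cS'$ lying in a strip and in a Euclidean lattice on which $\pi$ is injective. Fix $\chi$ equal to $1$ on $\pint(\cS')$. For continuous $\phi$ with $1_{\overline\cW}\le\phi\le1_{\cW'}$ put $B(x)=\sum_{p\in\cP'}\phi(p^\star)\zeta(x-p)$, where $\zeta$ is a sufficiently narrow tent function with $\zeta(0)=1$. The weight $\chi(\pint(y))B(\pi(y))$ equals $\phi(\pi(y)^\star)$ on $\cS'$ and vanishes elsewhere. Its distance from the indicator of the lift of $\cP$ is $\vol(\cB_1^d)(\int\phi\,dm_H-m_H(\overline\cW))$, which can be made arbitrarily small. Since $B$ is Bohr almost periodic, this weight is a uniform limit of nil weights with abelian $N$. This proves the claim.

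Nil weights also include continuous functions of real polynomials modulo one. By Weyl's theorem, $\{p\in\Z^d:\sqrt2\,|p|^2\in[0,\frac12]+\Z\}$ is therefore nil-almost periodic.

\subsection{Self-similar tilings}
Consider a repetitive self-similar tiling of finite local complexity with respect to translations, with inflation $x\mapsto\theta x$. Assume that $\theta$ is a Pisot number; integers $\theta\ge2$ are allowed. Let $\cP$ be its set of control points, or the control points of the tiles of some chosen types. Then $\cP$ is linearly repetitive \cite{So98}. The control points lie in $\Z[\theta]^dM$ for some $M\in\GL(d,\R)$, by a theorem going back to Kenyon and proved in \cite{So07}.

Passing from a tile to its parent writes each control point as $\theta p'+e$, where $p'$ is a control point and $e$ belongs to a fixed finite set. On iterating, $p'$ reaches a fixed bounded region. The other conjugates of $\theta$ have modulus less than one, so the conjugates of the points of $\cP M^{-1}$ are bounded. Hence $\cP$ is of algebraic type, and Theorem \ref{main}(c) applies regardless of the spectrum. A concrete set in class (c) is $\{p\in\Z^d:t(p_1)+\dots+t(p_d)\text{ even}\}$, where $t$ is a two-sided Thue-Morse sequence. Its diffraction has a singular continuous part.

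\subsection{A set with patch frequencies but no limit law}

\begin{prop}\label{counter}
There is a set $\cP\subset\Z^d$ with uniform patch frequencies and positive density such that, for $s=1$, $x=0$ and some $\xi$ and $\Lambda$, the left side of \eqref{maineq} does not converge.
\end{prop}

\begin{proof}
Fix $\Lambda$ with a bounded, compactly supported density. The limit law $F_0$ for $\Z^d$ has a power-law tail \cite{GW}. So we can fix $\xi_0$ with $F_0(\xi_0)>e^{-\vol\fZ_{\xi_0}}$. For $\cL_M=M\Z\times\Z^{d-1}$ and $\xi=M\xi_0$, the limit in \eqref{maineq} is $F_0(\xi_0)$. Put
\[
F_M=\int(1-1/M)^{\#(\Z^dg\cap\fZ_\xi)}\,d\mu(g).
\]
By invariance of $\mu$ we may replace $\fZ_\xi$ here by $M^{1/d}\fZ_{\xi_0}$. Thus $F_M\to e^{-\vol\fZ_{\xi_0}}$ as $M\to\infty$, and we fix $M$ with $F_M<F_0(\xi_0)$.

Tile $\R^d$ by cubes of side $l$, and in each cube independently use a uniformly chosen coset of $\cL_M$ in $\Z^d$. Call this random set $\mathcal Q_l$. For $v$ outside a set of measure $o(1)$ as $\rho\to0$, the points of $\Z^d$ within $\rho$ of a line in direction $v$ lie in different cubes. By Proposition \ref{equi} for $\ASL(d,\R)$, the expected value of the left side of \eqref{maineq} for $\mathcal Q_l$ tends to $F_M$.

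Changing a subset of $\Z^d$ in a given bounded region alters that left side by $o(1)$, uniformly in the subset. We may therefore build $\cP$ on a rapidly growing sequence of shells, using alternately $\cL_M$ and a suitable realisation of $\mathcal Q_l$, with $l\to\infty$. The left side of \eqref{maineq} then has upper limit at least $F_0(\xi_0)$ and lower limit at most $F_M$. Every bounded thickening of the boundaries of the shells and cubes used has Banach density zero. So $\cP$ has the same uniform patch frequencies as $\cL_M$.
\end{proof}

\section{Some preliminary observations}\label{secPrel}

\subsection{Generating functionals}
Call a sequence $(\rho_j,s_j,x_j)$ \emph{admissible} if $\rho_j\to0$, $\inf s_j>0$ and $|x_j|=O(T_j)$, where
\[
R_j=\rho_j^{1-d},\qquad T_j=\max(s_j,R_j).
\]
We usually omit the index from $\rho,s,R,T$, and write $D=D_\rho$. A \emph{test function} is a Riemann integrable Borel function $\varphi:\R^d\to[0,1]$ of bounded support. For a weight $a$ put
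\[
V_j(a)=\int\prod_{y\in\cL}\Bigl(1-a(y)\,\varphi\bigl((\pi(y)-x_j-sq)D(v)\bigr)\Bigr)\,d\Lambda(q,v).
\]
We call $a$ \emph{good} if, for each $\varphi$, $V_j(a)$ tends to a limit $V(a,\varphi)$ that is independent of $\Lambda$ and of the admissible sequence, and if $V(a,\cdot)$ is $\ASL(d,\R)$-invariant. A dilation of $\R^d$ only rescales $s$, $x_j$ and $\varphi$, so it preserves goodness.

The integrand lies in $[0,1]$. By approximation in total variation and linearity, we may and do assume that
\[
d\Lambda=\lambda_1(q)\lambda_2(v)\,dq\,dv
\]
with smooth probability densities $\lambda_1$, $\lambda_2$ of compact support in $\R^d$ and $\Sph\setminus\{-e_1\}$. Here $dv$ is the uniform probability measure. The symbol $\E$ denotes an expectation or a normalised average. Implied constants never depend on $j$.

The next lemma is a first moment approximation of the kind used in \cite{MS15,EB}.

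\begin{lem}\label{stable}
Suppose that $a,b_1,b_2,\dots$ are weights supported in one strip, that each $b_i$ is good, and that $\|a-b_i\|\to0$. Then $a$ is good, and $V(a,\varphi)=\lim_i V(b_i,\varphi)$.
\end{lem}

\begin{proof}
If $(p-sq)D(v)\in\supp\varphi$, then $|p-sq|\ll R$ and $p-sq$ is within $O(\rho)$ of $\R v$. For fixed $q$, this confines $v$ to a set of measure $O(R^{-1}|p-sq|^{1-d})$. Integration over $q$ gives $O(s^{-d})$ if $s\ge R$, and $O(R^{-1}(s+|p|)^{1-d})$ if $s\le R$. In both cases
\begin{equation}\label{first}
\Lambda\{(p-sq)D(v)\in\supp\varphi\}\ll T^{-1}(1+|p|)^{1-d},
\end{equation}
and the left side vanishes unless $|p|\ll T$.

Use $|\prod(1-\alpha_y)-\prod(1-\beta_y)|\le\sum|\alpha_y-\beta_y|$, and apply \eqref{first} with $p=\pi(y)-x_j$. The strip contains $O(1)$ lattice points above each unit ball. Splitting the sum at $|p|=\eta T$, we obtain
\[
\limsup_j|V_j(a)-V_j(b_i)|\ll\eta+\eta^{1-d}\|a-b_i\|\qquad(0<\eta<1),
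\]
with a constant independent of $i$ and $\eta$. Let $i\to\infty$ and then $\eta\to0$.
\end{proof}

\subsection{Uniform functions}
We use Gowers' box inequality, which follows from $k$ applications of Cauchy-Schwarz. Let $t_1,\dots,t_k$ be independent random variables and let $h(t_1,\dots,t_k)$ be real and bounded. If $|h_r|\le1$ and $h_r$ does not depend on $t_r$, then
\begin{equation}\label{box}
\Bigl|\E\,h\prod_{r=1}^kh_r\Bigr|^{2^k}\le\E_{t^0,t^1}\prod_{\epsilon\in\{0,1\}^k}h(t_1^{\epsilon_1},\dots,t_k^{\epsilon_k}),
\end{equation}
where $t^0,t^1$ are independent copies of $(t_1,\dots,t_k)$.

For a bounded Lipschitz function $f:\R^d\to\R$ put
\[
\square_{k,L,v}f(x)=\E_{t^0,t^1\in[0,L]^k}\prod_{\epsilon\in\{0,1\}^k}f\bigl(x+(t_1^{\epsilon_1}+\dots+t_k^{\epsilon_k})v\bigr).
\]
This function is non-negative, and it depends continuously on $(L,v)$ in the supremum norm. A bounded function $h$ on $\R^d$ has \emph{mean} $\Mean(h)$ if $h(T\,\cdot)$ converges weak-$*$ in $L^\infty(\R^d)$ to the constant $\Mean(h)$ as $T\to\infty$. We call $f$ \emph{uniform} if every $\square_{k,L,v}f$ has a mean, and
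\[
\lim_{L\to\infty}\Mean(\square_{k,L,v}f)=0\qquad\text{for all $k$ and almost all $v$.}
\]
For $B:\R^d\to[0,1]$ and $\chi\in C_c(\R^m,[0,1])$, we write $\chi B$ for the weight $\chi(\pint(y))B(\pi(y))$.

Let $(S_x)_{x\in\R^d}$ be an ergodic measure-preserving action on a standard probability space. We need the following known facts.
\begin{itemize}
\item[(i)] $S_u$ is ergodic for almost every $u\in\R^d$ \cite{PuSh}.
\item[(ii)] The Host-Kra factors $\cZ_k$ are the same for all ergodic $S_u$ \cite{FK,Z}. As an $\R^d$-system, each $\cZ_k$ is an inverse limit of actions by translations on nilmanifolds \cite{HK,Z}. Put $\cZ=\bigvee_k\cZ_k$.
\item[(iii)] Let $S_u$ be ergodic, and let $f_\epsilon$, $\epsilon\in\{0,1\}^k$, be bounded with $\E(f_\epsilon\mid\cZ)=0$. Then the averages of $\E\prod_\epsilon f_\epsilon\circ S_u^{\epsilon\cdot l}$ over $l$ in any sequence of boxes of $\Z^k$ with sides tending to infinity converge to zero \cite[Sec.~13]{HK}.
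\end{itemize}
The nilmanifolds in (ii) are connected, since $\R^d$ acts ergodically. We may therefore present them as quotients of connected, simply connected groups.

\begin{prop}\label{decomp}
Let $A$ be a measurable function with values in $[0,1]$ such that the functions $A_\omega(x)=A(S_x\omega)$ have a common Lipschitz constant. For almost every $\omega$ there is a Lipschitz function $B_\omega:\R^d\to[0,1]$ with the following properties. The difference $A_\omega-B_\omega$ is uniform. For every $\cL$ and $\chi$, the weight $\chi B_\omega$ is a $\|\cdot\|$-limit of nil weights with the same $\chi$.
\end{prop}

\begin{proof}
Let $B=\E(A\mid\cZ)$ and $f=A-B$. Since $\cZ$ is invariant, $\|B\circ S_x-B\|_\infty\ll|x|$. Averaging over shrinking balls gives a version of $B$ for which $B_\omega(x)=B(S_x\omega)$ is Lipschitz for almost all $\omega$.

By the pointwise ergodic theorem for dilated boxes, $\square_{k,L,v}f_\omega$ almost surely has mean $\E_\omega\square_{k,L,v}f_\omega(0)$. By continuity, this holds for all $(k,L,v)$ simultaneously. For almost every $v$ there is $r>0$ such that $S_{rv}$ is ergodic. Up to an error $O(r/L)$ we may assume $L\in r\Z$. Split each variable $t_i^\epsilon/r$ into its integer and fractional parts, and fix the fractional parts. The remaining expectation is an average of the expressions in (iii), with translates of $f$ as the $f_\epsilon$. It tends to zero as $L\to\infty$. Dominated convergence shows that $f_\omega$ is uniform.

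By (ii) there are continuous $[0,1]$-valued functions $B^i$ on nilmanifold factors with $\E|B-B^i|\to0$. Almost surely, $|B_\omega-B^i_\omega|$ has mean $\E|B-B^i|$ for each $i$. Let $\zeta_\delta\ll\delta^{-d}$ be a continuous probability density supported in $\cB_\delta^d$. Then $\chi(B^i_\omega*\zeta_\delta)$ is a nil weight, and
\[
|B_\omega-B^i_\omega*\zeta_\delta|\le O(\delta)+|B_\omega-B^i_\omega|*\zeta_\delta .
\]
Summing over the lattice points in the strip gives
\[
\|\chi B_\omega-\chi(B^i_\omega*\zeta_\delta)\|\ll\delta+\delta^{-d}\,\E|B-B^i|.
\]
Let $i\to\infty$ and then $\delta\to0$.
\end{proof}

Means also control averages over thin cylinders of random direction. Put
\[
Q_v(T,s)=\{x\in\R^d:|x\cdot v|\le T,\ \dist(x,\R v)\le s\}.
\]

\begin{lem}\label{tubes}
Let $h_v\ge0$, $v\in\Sph$, be bounded functions that have means and depend continuously on $v$ in the supremum norm. For every admissible sequence and every $C\ge1$,
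\[
\limsup_j\int\E_{x\in x_j+CQ_v(T,s)}h_v(x)\,dv\le2^d\int\Mean(h_v)\,dv.
\]
\end{lem}

\begin{proof}
Since $h_v\ge0$, we may dilate the cylinder by any $c\in[1,2]$ at the cost of a factor $2^d$. So the integral on the left is at most $2^d$ times the average over $x'\in CQ_{e_1}(1,s/T)$ of
\begin{equation}\label{rot}
\int_1^2\int_{\SO(d)}h_{e_1k}(x_j+Tcx'k)\,dk\,dc .
\end{equation}
The proportion of $x'$ with $|x'|<\eta$ is at most $\eta$. It suffices to show that \eqref{rot} tends to $\int\Mean(h_v)\,dv$, uniformly for $\eta\le|x'|\le2C$.

Approximate $h_v$ uniformly by $\sum_i\chi_i(v)h_{v_i}$, where $(\chi_i)$ is a finite continuous partition of unity. The image of $\chi_i(e_1k)\,dk\,dc$ under $(k,c)\mapsto x''+cx'k$ has a density in $L^1(\R^d)$, which depends continuously on $x''$ and on $x'\ne0$. As $x''=x_j/T$ is bounded, these densities lie in a compact subset of $L^1$. Weak-$*$ convergence of a bounded family is uniform on such a set, and the claim follows.
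\end{proof}

\section{Dynamics on spaces of lattices with nil marks}\label{secDyn}

We use the following form of Shah's uniform equidistribution theorem.

\begin{thm}[Shah \cite{Sh}]\label{shah}
Let $X$ be the quotient by a lattice of a connected Lie group containing $\SL(d,\R)$, with invariant probability measure $\mu$. Let $t_j\to\infty$, and let $z_j\to z$ in $X$, where $z\SL(d,\R)$ is dense. Let $v:[0,\eta]\to\Sph\setminus\{-e_1\}$ be an analytic curve whose image spans $\R^d$. If $r$ is uniform in $[0,\eta]$, then the law of $z_jK(v(r))\Phi^{t_j}$ tends to $\mu$.
\end{thm}

This is Theorem 1.8 in the arXiv version of \cite{Sh}, applied to the curve $K(v(r))^{-1}$, whose first row is $v(r)$. For a given test function and error, the estimate there is uniform on compact sets avoiding a compact exceptional set. The exceptional points have non-dense $\SL(d,\R)$-orbits, so a neighbourhood of $z$ avoids them.

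The conclusion also holds when $v$ has law $\lambda_2(v)\,dv$. Indeed, use stereographic coordinates on $\Sph\setminus\{-e_1\}$. No translate of the curve $(r,r^2,\dots,r^{d-1})$, $0\le r\le\eta$, lies in a sphere or a hyperplane, so the theorem applies to each translate. The convolution of an $L^1$ density with the parameter measure of this curve tends to that density in $L^1$ as $\eta\to0$.

Write $\tr_x\in\ASL(d,\R)$ for translation by $x$. The next statement extends \cite[Thm.~4.7]{MS14}. The first step of its proof follows \cite[Prop.~4.5]{MS14}.

\begin{prop}\label{equi}
Let $\Gamma$ be a lattice in a connected Lie group $G\supset\ASL(d,\R)$, and let $z_0\in\Gamma\backslash G$. Suppose that $\cY=\overline{\{z_0\tr_x:x\in\R^d\}}$ is compact and minimal under translations. Let $\mu$ be the homogeneous probability measure on $X=\overline{z_0\ASL(d,\R)}$ given by Ratner's theorem \cite{Ra}. Then, for every admissible sequence, the law of $z_0\tr_{-x_j-sq}D(v)$ tends to $\mu$.
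\end{prop}

\begin{proof}
Let $z=\Gamma g\in\cY$. By minimality, $z\ASL(d,\R)$ is dense in $X$. For $e\in\R^d$, Ratner's theorem gives $\overline{z\tr_e\SL(d,\R)}=\Gamma H_eg\tr_e$. Here $H_e$ contains $g\tr_e\SL(d,\R)\tr_e^{-1}g^{-1}$ and belongs to a fixed countable family of subgroups \cite[Cors.~A, B]{Ra}. The stabilisers of two distinct points of $\R^d$ generate $\ASL(d,\R)$. So if $H_e=H_{e'}$ with $e\ne e'$, then $H_e\supset g\ASL(d,\R)g^{-1}$. It follows that $z\tr_e\SL(d,\R)$ is dense in $X$ for all but countably many $e$.

Fix $\eta>0$ and a bounded continuous function $\psi$ on $X$. If $z_j\to z$ in $\cY$, then Theorem \ref{shah} and dominated convergence give
\[
\E_{e\in\cB_\eta^d}\int\psi(z_j\tr_eD(v))\lambda_2(v)\,dv\to\int\psi\,d\mu.
\]
Since $\cY$ is compact, this convergence is uniform over all starting points in $\cY$. Finally, adding an independent uniform element of $\cB_\eta^d$ to $-x_j-sq$ changes its law by $O(\eta/s)$ in total variation. Let $\eta\to0$.
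\end{proof}

We say that a weight $a$ has \emph{density} $\bar n$ if $T^{-d}\sum_ya(y)\delta_{\pi(y)/T}\to\bar n\vol$ vaguely. Densities of point sets are understood in the same sense.

\begin{prop}\label{nilgood}
Every nil weight is good and has a density.
\end{prop}

\begin{proof}
Let $b$ be as in \eqref{nilweight}. After a dilation, $\cL=\Z^ng_0$ with $g_0\in\ASL(n,\R)$. We use a group of polynomial maps, as in \cite{Le}. Let $\mathfrak n=\mathfrak n_1\supset\mathfrak n_2\supset\cdots$ be the lower central series of the Lie algebra of $N$. Under the pointwise bracket,
\[
\mathfrak p=\sum_{i\ge1}\R[l_1,\dots,l_n]_{\deg\le i}\otimes\mathfrak n_i
\]
is a finite-dimensional nilpotent Lie algebra. So $\Pol=\exp\mathfrak p$ is a simply connected nilpotent Lie group of maps $\R^n\to N$.

The subgroup $\Pol_\Delta=\{p:p(\Z^n)\subset\Delta\}$ is discrete, because $p$ is determined by finitely many of its values on $\Z^n$. It contains $l\mapsto\delta^{P(l)}$ whenever $\delta\in\Delta\cap\exp\mathfrak n_i$ and $P$ is an integer polynomial of degree at most $i$. The logarithms of these maps span $\mathfrak p$. Hence $\Pol_\Delta$ is a cocompact lattice in $\Pol$ \cite[Ch.~II]{Rag}.

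Let $G=\ASL(n,\R)\ltimes\Pol$, with the product
\[
(g,p)(g',p')=\bigl(gg',\ l\mapsto p(l)p'(lg)\bigr).
\]
Then $\Gamma=\ASL(n,\Z)\ltimes\Pol_\Delta$ is a lattice in $G$. The marked lattice $\{(lg,\Delta p(l)):l\in\Z^n\}$ depends only on the coset $\Gamma(g,p)$. Embed $\ASL(d,\R)$ in $G$ through its action on the first $d$ coordinates. Right multiplication by this subgroup moves the points and preserves their marks.

Put $p_0(l)=n_0\iota(lg_0)$ and $z_0=\Gamma(g_0,p_0)$. The translation orbit of $z_0$ lies in the compact nilmanifold $z_0(\R^n\ltimes\Pol)$. Its closure $\cY$ is therefore minimal and uniquely ergodic. Now $V_j(b)$ is the expectation of $\Psi(z_0\tr_{-x_j-sq}D(v))$, where
\[
\Psi(\Gamma(g,p))=\prod_{l\in\Z^n}\Bigl(1-\varphi(\pi(lg))\,\chi(\pint(lg))\,\phi(\Delta p(l))\Bigr).
\]
This bounded function is continuous wherever no $\pi(lg)$ is a discontinuity point of $\varphi$. That condition holds almost everywhere for any translation-invariant measure. Proposition \ref{equi} gives $V_j(b)\to\int\Psi\,d\mu$. As $\mu$ is $\ASL(d,\R)$-invariant, $b$ is good.

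The existence of the density follows by applying unique ergodicity of $\cY$ to the continuous function $\sum_l\zeta_1(\pi(lg))\chi(\pint(lg))\phi(\Delta p(l))$.
\end{proof}

\section{Horospherical measures on the space of marked lattices}\label{secMark}

Fix a number field $\K\subset\R$ and an invertible affine map $g_0$ of $\R^d$. Let $\cL=\{(yg_0,y^*):y\in\cO^d\}$. This section proves the following comparison theorem.

\begin{thm}\label{compare}
Let $A,B:\R^d\to[0,1]$ be Lipschitz, and suppose that $f=A-B$ is uniform. Then $V_j(\chi A)-V_j(\chi B)\to0$ for all $\chi$, $\varphi$, $\Lambda$ and every admissible sequence.
\end{thm}

\subsection{Limit measures}
After a dilation, and a sign change in one coordinate of $\cO^d$, we may assume $g_0\in\ASL(d,\R)$. Put
\[
G=\ASL(d,\R)\times\ASL(d,\K'),\qquad\Gamma=\ASL(d,\cO),
\]
with $\Gamma$ embedded diagonally. We call the two factors physical and internal. Let $G^1$ and $\Gamma^1$ be the corresponding special linear groups, and let $\bar g\in G^1$ be the linear part of $g\in G$.

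The image of $\cO$ in $\K'$ is dense, and elementary matrices and translations generate $\ASL(d,\K')$. Hence $\Gamma\ASL(d,\R)$ is dense in $G$. Translation orbits in $\Gamma\backslash G$ are linear orbits in tori. So Proposition \ref{equi} shows that the law of $\Gamma g_j(q,v)$ tends to Haar measure, where
\[
g_j(q,v)=g_0\tr_{-x_j-sq}D(v).
\]

Let $\Omega=([0,1]^2)^{\cO^d}$, with coordinate functions $(\mathsf A_y,\mathsf B_y)$, and put $\mathsf f_y=\mathsf A_y-\mathsf B_y$. The group $\Gamma$ acts on $\Omega$ by $(\gamma\omega)_y=\omega_{y\gamma}$. Let $\omega^0_y=(A(yg_0),B(yg_0))$. Since $\Omega$ is compact, the laws of $\Gamma(g_j(q,v),\omega^0)$ on $\Gamma\backslash(G\times\Omega)$ are tight. We pass to a subsequence along which they converge, and lift the limit to a $\Gamma$-invariant measure $\int\delta_g\otimes\nu_g\,dg$ on $G\times\Omega$. The $\nu_g$ are probability measures, and
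\begin{equation}\label{equiv}
\nu_{\gamma g}=\gamma_*\nu_g\qquad\text{for all $\gamma\in\Gamma$ and almost all $g$.}
\end{equation}

Let $U$ be the abelian subgroup of the physical factor consisting of the maps
\[
z\mapsto z+(0,w+z_1u),\qquad u,w\in\R^{d-1}.
\]
Write $n(u)$ for this map when $w=0$.

\begin{lem}\label{Uinv}
For every $u'\in U$ we have $\nu_{gu'}=\nu_g$ for almost all $g$.
\end{lem}

\begin{proof}
Right multiplication of $g_j(q,v)$ by $\tr_{(0,w)}$ amounts, for each $v$, to translating $q$ by $O(\rho/s)$. This changes $\Lambda$ by $o(1)$ in total variation.

Next let $t=-\log\rho$, so that $\Phi^tn(u)=n(\rho^du)\Phi^t$. Let $v'$ be the unit vector along $e_1n(-\rho^du)K(v)^{-1}$. Then $K(v)n(\rho^du)=K(v')p$, where $p$ has first row in $\R e_1$ and $p\to1$ uniformly on $\supp\lambda_2$. Therefore $\Phi^{-t}p\Phi^t\to1$, and
\[
g_j(q,v)n(u)=g_j(q,v')\,\Phi^{-t}p\Phi^t.
\]
The map $v\mapsto v'$ tends to the identity in $C^1$ near $\supp\lambda_2$. Testing against compactly supported continuous functions shows that the limit measure is right $U$-invariant.
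\end{proof}

\subsection{Collinear correlations}
Call $y_1,\dots,y_k\in\cO^d$ \emph{collinear} if they lie in $y_1+\cO h$ for some non-zero $h\in\cO^d$.

\begin{prop}\label{collinear}
If $k\ge1$ and $y_1,\dots,y_k$ are distinct and collinear, then
\begin{equation}\label{colleq}
\int\mathsf f_{y_1}\cdots\mathsf f_{y_k}\,d\nu_g=0\qquad\text{for almost all }g.
\end{equation}
\end{prop}

\begin{proof}
By \eqref{equiv} we may assume $y_r=\alpha_rh$, where the $\alpha_r\in\cO\subset\R$ are distinct and $\alpha_1=0$. It suffices to integrate the left side of \eqref{colleq} against functions $\psi_0(\bar g)\psi_1(z)\psi_2(z')$, where $(z,z')$ is the translation part of $g$ and the $\psi_i$ are smooth and compactly supported. We may also assume that the first physical coordinate of $h\bar g$ does not vanish on $\supp\psi_0$, since this condition defines an open set of full measure.

For $\gamma=(\beta,y)\in\Gamma$ put $h_\beta=h\beta\bar g_0\in\R^d$. Define
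\[
\Pi(x,h')=\prod_{r=1}^kf(x+\alpha_rh'),\qquad
\Psi_v(x)=\int\psi_1\bigl((x-x_j-sq)D(v)\bigr)\lambda_1(q)\,dq.
\]
Unfolding, we must show that
\[
I_j=\int\sum_{\beta\in\Gamma^1}\psi_0(\beta\bar g_0D(v))\sum_{y\in\cO^d}\psi_2(y^*)\,\Psi_v(yg_0)\,\Pi(yg_0,h_\beta)\,\lambda_2(v)\,dv\to0.
\]
For each $v$ only $O(1)$ elements $\beta$ contribute, by discreteness of $\Gamma^1$. The function $\Psi_v$ is supported in $x_j+CQ_v(T,s)$, and
\begin{equation}\label{Psibounds}
|\Psi_v|+s|\nabla\Psi_v|+R\,|v\cdot\nabla\Psi_v|\ll(\rho/s)^{d-1}\min(1,R/s)=s^{1-d}T^{-1}.
\end{equation}
For the second term the derivative is moved onto $\lambda_1$, and for the third it is kept on $\psi_1$. Below, $C$ may increase from line to line.

\emph{Step 1: the sum over $y$.}
Only $O(s^{d-1}T)$ points $yg_0$ with $\psi_2(y^*)\ne0$ lie within distance one of $\supp\Psi_v$. The function $\Pi$ is Lipschitz. By \eqref{Psibounds}, the sum over $y$ therefore equals
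\[
\int P(x)\Psi_v(x)\Pi(x,h_\beta)\,dx+O(\delta),\qquad P(x)=\sum_y\psi_2(y^*)\zeta_\delta(x-yg_0).
\]
The function $P$ is the restriction to $\R^d$ of a continuous periodic function on $\R^d\times(\K')^d$. So it is a uniform limit of trigonometric polynomials. Since $\int|\Psi_v|\ll1$, it suffices to treat $P(x)=e^{i\kappa\cdot x}$ for a fixed $\kappa\in\R^d$. Denote the corresponding version of $I_j$ by $I_j'$.

Fix $L\ge1$, and put
\[
\Theta(v,x,h')=\bigl|\E_{t_1\in[0,L]}\,e^{it_1\kappa\cdot v}\,\Pi(x+t_1v,h')\bigr|.
\]
Substitute $x+t_1v$ for $x$ and average over $t_1$. By \eqref{Psibounds},
\begin{equation}\label{step1}
|I_j'|\ll\frac LR+\int\sum_\beta|\psi_0(\beta\bar g_0D(v))|\;\E_{x\in x_j+CQ_v(T,s)}\Theta(v,x,h_\beta)\,dv.
\end{equation}

\emph{Step 2: the sum over $\beta$.}
For the contributing $\beta$ the vector $(h\beta)^*$ is bounded. So $h_\beta$ lies in a fixed uniformly discrete set. Also $|h_\beta|\asymp R$ and $\dist(h_\beta,\R v)\ll\rho$. Hence a given value of $h_\beta$ occurs only for $v$ in a set of measure $O((\rho/R)^{d-1})=O(R^{-d})$.

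Let $0<\eta<1$. Replace $h_\beta$ by a uniform random point $h'$ within distance $\eta$ of it. Replace $v$ by a uniform random direction $v'$ within distance $1/R$ of it. This changes $\Theta$ by $O(\eta+L/R)$. We have $h'\in CQ_{v'}(R,1)$. Since $T/R\ll s$, we also have $Q_v(T,s)\subset CQ_{v'}(T,s)$. The resulting measure on pairs $(v',h')$ has density
\[
O(R^{-d}\cdot R^{d-1}\cdot\eta^{-d})=O(\eta^{-d}R^{-1}).
\]
As $\vol Q_{v'}(R,1)\asymp R$, we deduce from \eqref{step1} that
\begin{equation}\label{step2}
|I_j'|\ll\eta+\frac LR+\eta^{-d}\int\E_{h'\in CQ_v(R,1)}\,\E_{x\in x_j+CQ_v(T,s)}\Theta(v,x,h')\,dv.
\end{equation}

\emph{Step 3: Cauchy-Schwarz.}
For $t_0,t_2,\dots,t_k\in[0,L]$, substitute
\[
x\mapsto x+\Bigl(t_0+\sum_{r\ge2}t_r\Bigr)v,\qquad h'\mapsto h'-\sum_{r\ge2}\frac{t_r}{\alpha_r}\,v.
\]
This changes the double average in \eqref{step2} by $O(L/R)$. Now average over these variables. The first factor of $\Pi$ becomes $f(x+(t_0+t_1+\dots+t_k)v)$. For $r\ge2$, the $r$th factor does not depend on $t_r$. The exponential does not depend on $t_0$. The absolute value in $\Theta$ can be replaced by a unimodular factor that does not depend on $t_1$. By \eqref{box}, the average is at most $(\square_{k+1,L,v}f(x))^{2^{-k-1}}$. Jensen's inequality and Lemma \ref{tubes} give
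\[
\limsup_j|I_j'|\ll\eta+\eta^{-d}\Bigl(\int\Mean(\square_{k+1,L,v}f)\,dv\Bigr)^{2^{-k-1}},
\]
with a constant independent of $L$ and $\eta$. As $f$ is uniform, we conclude by letting $L\to\infty$ and then $\eta\to0$.
\end{proof}

\subsection{From collinear to arbitrary configurations}
The next result does not use the origin of the measures $\nu_g$.

\begin{thm}\label{rigid}
Let $(\nu_g)_{g\in G}$ be a measurable family of probability measures on $\Omega$ that satisfies \eqref{equiv} and the conclusions of Lemma \ref{Uinv} and Proposition \ref{collinear}. Let $y_1,\dots,y_k\in\cO^d$ be any distinct points, and let $\mathsf C^r\in\{\mathsf A,\mathsf B\}$ for $r\ge2$. Then
\[
c(g):=\int\mathsf f_{y_1}\prod_{r=2}^k\mathsf C^r_{y_r}\,d\nu_g=0\qquad\text{for almost all }g.
\]
\end{thm}

The idea is as follows. When $\Gamma^1\bar g\Phi^{-t}$ is far out in the cusp, $\Gamma$ contains a large box of commuting unipotent elements that barely move the coset $gU$. The average of $c$ over this box is small by Cauchy-Schwarz. Such $g$ are rare, but mixing spreads them evenly over $G$.

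\begin{proof}
The case $k=1$ is part of the hypothesis, so let $k\ge2$. After a change on a null set, $c$ is a bounded Borel function on $G/U$. Let $\cC\subset G$ be a compact set on which the first physical coordinates of $y_1g,\dots,y_kg$ are distinct. Such sets exhaust $G$ up to a null set. It suffices to prove $\int_\cC|c|=0$.

Fix a compact set $\mathcal U\subset U$ of Haar measure one and a compact identity neighbourhood $\mathcal V\subset G$. Put $\cC'=\cC\mathcal V\mathcal U$, where we assume $1\in\mathcal U$. Fix a compact identity neighbourhood $\cN\subset G^1$ such that the physical $(1,1)$ entry of $w^{-1}$ is at least $\frac12$ for $w\in\cN$. Let $c'$ be any function in $C_c(G/U)$. We take an integer $J\ge1$, then a small $\eta>0$, and then a large $t$.

Let $a_\eta=\operatorname{diag}(\eta^{-1},\eta,1,\dots,1)\in G^1$, with the same entries at all places. For $\beta\in\Gamma^1$ put
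\[
E_\beta=\{g\in\cC:\beta\bar g\Phi^{-t}\in a_\eta\cN\},\qquad
E'_\beta=\{g\in\cC':\beta\bar g\Phi^{-t}\in a_\eta\cN^3\}.
\]
The lattice $\Gamma^1$ is irreducible, so $\Phi^t$ is mixing on $\Gamma^1\backslash G^1$ by Moore's theorem. Normalise the Haar measure $m_1$ of $G^1$ so that $\Gamma^1$ has covolume one. For bounded measurable $\phi$ we obtain, as $t\to\infty$,
\begin{equation}\label{mix}
\sum_\beta\int_{E_\beta}\phi\to m_1(\cN)\int_\cC\phi,\qquad
\sum_\beta\int_{E'_\beta}\phi\to m_1(\cN^3)\int_{\cC'}\phi.
\end{equation}
These limits do not depend on $\eta$.

Fix $\beta$. Let $h$ be the second row of $\beta$, and let $\ell$ be the first column of $\beta^{-1}$. Then $h\ell=0$. For $\mathbf i=(i_2,\dots,i_k)\in\{1,\dots,J\}^{k-1}$ we can therefore define $\gamma_{\mathbf i}\in\Gamma$ by
\[
y\gamma_{\mathbf i}=y+\sum_{r=2}^ki_r\,\bigl((y-y_r)\ell\bigr)\,h.
\]
All estimates in the next three steps are uniform in $\beta$, $\mathbf i$ and $g\in E_\beta$. For such $g$, write $\beta\bar g\Phi^{-t}=a_\eta w$ with $w\in\cN$. Then
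\begin{equation}\label{hl}
h\bar g=h_*\Phi^t,\qquad\bar g^{-1}\ell=\Phi^{-t}\ell_*,\qquad\text{where }h_*=\eta\,e_2w,\quad\ell_*=\eta\,w^{-1}e_1^{\mathrm T}.
\end{equation}

\emph{Step 1: $\gamma_{\mathbf i}$ barely moves $gU$.}
We claim that
\begin{equation}\label{near}
\gamma_{\mathbf i}gU=gbU,\qquad b=1+O(J\eta^2),\qquad\Phi^t\bar b\,\Phi^{-t}=1+O(J\eta^2).
\end{equation}
Put $z^{(r)}=y_rg$; these points are bounded. The element $g^{-1}\gamma_{\mathbf i}g$ is the map
\[
z\mapsto z+\sum_ri_r\bigl((z-z^{(r)})\Phi^{-t}\ell_*\bigr)h_*\Phi^t.
\]
In the internal factor $\Phi^t$ is trivial, so this map is $1+O(J\eta^2)$ there. We take it as the internal part of $b$.

In the physical factor, its linear part is $\Phi^{-t}(1+\sum_ri_r\ell_*h_*)\Phi^t$. The middle matrix is $1+O(J\eta^2)$. It factors as $b_*n(u)$, where $b_*=1+O(J\eta^2)$ has first row in $\R e_1$. Conjugation multiplies the entries of $b_*$ below the $(1,1)$ entry by $e^{-dt}$ and fixes the others. So $\Phi^{-t}b_*\Phi^t=1+O(J\eta^2)$, while $\Phi^{-t}n(u)\Phi^t\in U$. The first coordinate of the translation part is
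\[
\zeta=-\sum_ri_r\,(z^{(r)}\Phi^{-t}\ell_*)\,(h_*\Phi^t)_1
=O\bigl(J\cdot\eta e^{(d-1)t}\cdot\eta e^{-(d-1)t}\bigr)=O(J\eta^2).
\]
All translations with vanishing first coordinate belong to $U$. Thus \eqref{near} holds with physical part $b=(\Phi^{-t}b_*\Phi^t,\zeta e_1)$.

\emph{Step 2: a change of variables.}
For $\eta$ small and $t$ large, \eqref{near} gives $gb\,\mathcal U\subset E'_\beta$. Here we use that $\Phi^t\bar u\Phi^{-t}\to1$ uniformly for $u\in\mathcal U$. So every coset of $U$ that meets $\gamma_{\mathbf i}E_\beta$ meets $E'_\beta$ in a set of Haar measure at least one. It meets $\gamma_{\mathbf i}E_\beta$ in a set of measure at most $M_\cC$, the Haar measure of $\cC^{-1}\cC\cap U$. Both $G$ and $U$ are unimodular. Integrating first over $U$ and then over $G/U$, we get
\begin{equation}\label{change}
\int_{E_\beta}|c-c'|(\gamma_{\mathbf i}g)\,dg\le M_\cC\int_{E'_\beta}|c-c'|.
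\end{equation}

\emph{Step 3: the average over $\mathbf i$ is small.}
For $r\ge2$ let $\alpha_r=(y_1-y_r)\ell\in\cO$. By \eqref{hl}, in the physical embedding,
\[
\alpha_r=(z^{(1)}-z^{(r)})_1\,e^{(d-1)t}(\ell_*)_1+O(\eta e^{-t}).
\]
Our choice of $\cC$ and $\cN$ ensures that $\alpha_r\ne0$ for large $t$. By \eqref{equiv}, for almost every $g$,
\[
\E_{\mathbf i}\,c(\gamma_{\mathbf i}g)=\int\E_{\mathbf i}\,\mathsf f_{y_1\gamma_{\mathbf i}}\prod_{r\ge2}\mathsf C^r_{y_r\gamma_{\mathbf i}}\,d\nu_g.
\]
For $r\ge2$ the point $y_r\gamma_{\mathbf i}$ does not depend on $i_r$. Also $y_1\gamma_{\mathbf i}=y_1+\sum_ri_r\alpha_rh$. Jensen's inequality and \eqref{box} yield
\[
|\E_{\mathbf i}\,c(\gamma_{\mathbf i}g)|^{2^{k-1}}\le\E_{\mathbf i^0,\mathbf i^1}\int\prod_{\epsilon\in\{0,1\}^{k-1}}\mathsf f_{y_1+\sum_ri_r^{\epsilon_r}\alpha_rh}\,d\nu_g.
\]
The $2^{k-1}$ points on the right are collinear. When they are distinct, the integral vanishes by \eqref{colleq}. There are only countably many configurations, so one null set of $g$ serves for all of them. Since the $\alpha_r$ are non-zero, any two of the points coincide with probability at most $1/J$. Hence
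\begin{equation}\label{small}
|\E_{\mathbf i}\,c(\gamma_{\mathbf i}g)|\le(4^k/J)^{2^{1-k}}\qquad\text{for almost all }g\in E_\beta.
\end{equation}

\emph{Step 4: conclusion.}
By \eqref{near} and uniform continuity, $|c'(\gamma_{\mathbf i}g)-c'(g)|\le\varepsilon(J\eta^2)$ on $E_\beta$, where $\varepsilon(r)\to0$ as $r\to0$. Together with \eqref{small}, this gives
\[
|c'(g)|\le(4^k/J)^{2^{1-k}}+\varepsilon(J\eta^2)+\E_{\mathbf i}|c-c'|(\gamma_{\mathbf i}g)
\]
almost everywhere on $E_\beta$. Integrate over $E_\beta$, apply \eqref{change}, and sum over $\beta$. Let $t\to\infty$, using \eqref{mix}. Then let $\eta\to0$, and finally $J\to\infty$. We obtain
\[
\int_\cC|c'|\le M_\cC\,\frac{m_1(\cN^3)}{m_1(\cN)}\int_{\cC'}|c-c'|.
\]
The constant is independent of $c'$. We may let $c'\to c$ in $L^1(\cC')$, and so $\int_\cC|c|=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{compare}]
Put $\theta_y(g)=\varphi(\pi(yg))\chi(\pint(yg))$. The function
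\[
\prod_{y\in\cO^d}(1-\theta_y(g)\mathsf A_y)-\prod_{y\in\cO^d}(1-\theta_y(g)\mathsf B_y)
\]
on $G\times\Omega$ is bounded and $\Gamma$-invariant. It is continuous at $(g,\omega)$ for all $g$ outside a Haar null set. Its expectation at $(g_j(q,v),\omega^0)$ is $V_j(\chi A)-V_j(\chi B)$. Along our subsequence, this tends to its integral against the limit measure.

For fixed $g$ the products are finite. Telescoping and expanding writes their difference as a finite linear combination of the monomials in Theorem \ref{rigid}. So the integral is zero. Every subsequence has a further subsequence to which this argument applies, and the theorem follows.
\end{proof}

\section{Proofs of the main theorems}\label{secProofs}

Call a point set \emph{good} if it is the injective projection of a set $\cS$ whose indicator is a good weight. The numbers $V_j(1_\cS)$ depend only on the point set, and so does goodness.

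\subsection{Proof of Theorem \ref{process}}
We first show that $\cP$ is good and has a positive density.

In case (a), goodness follows from Proposition \ref{nilgood} and Lemma \ref{stable}. The existence of a density passes to $\|\cdot\|$-limits, and the density is positive because $\|1_\cS\|>0$.

In case (b), let $S_x\cP=\cP-x$. Apply Proposition \ref{decomp} to the countably many functions
\[
A^{(l)}(\cP)=\max\bigl(0,1-l\dist(0,\cP)\bigr),\qquad l=1,2,\dots
\]
Take a realisation outside the resulting null sets that satisfies \eqref{algtype}. Choose $\chi$ equal to $1$ on $\cW$. The set $\{yg_0:y\in\cO^d,\ y^*\in\supp\chi\}$ is uniformly discrete. So for large $l$ the weight $\chi A^{(l)}_\cP$ is exactly the indicator of the lift of $\cP$ to $\cL$. The corresponding weight $\chi B_\cP$ is good, by Propositions \ref{decomp} and \ref{nilgood} and Lemma \ref{stable}. Theorem \ref{compare} shows that $\cP$ is good, with
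\begin{equation}\label{formula}
V(\cP,\varphi)=V(\chi B_\cP,\varphi).
\end{equation}
By ergodicity the minimal distance in $\cP$ is almost surely a positive constant. The intensity is therefore finite and positive, and by the ergodic theorem it is almost surely the density of $\cP$.

In case (c), the set $\cP-\cP$ is uniformly discrete. Hence the closure of the translation orbit of $\cP$ is compact, and every bounded patch of any of its elements $\cP'$ is a translate of a patch of $\cP$. In particular $\cP'-\cP'\subset\cP-\cP$, so $\cP'$ is of algebraic type. The orbit closure carries an ergodic invariant measure. By case (b), it contains a good set $\cP'$ with positive density.

Given an admissible sequence, $V_j(\cP)$ depends only on $(\cP-x_j)\cap\cB^d_{CT_j}$ for some $C$. By linear repetitivity, this patch equals $(\cP'-x_j')\cap\cB^d_{CT_j}$ for some $x_j'$ with $|x_j'|\ll T_j$. The sequence $(\rho_j,s_j,x_j')$ is again admissible. So $\cP$ is good, with the same limits as $\cP'$. The same comparison shows that $\cP$ has the density of $\cP'$.

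In all three cases, \eqref{first} bounds the expected number of points of $(\cP-x_j-sq)D(v)$ in any bounded set. These processes are therefore tight. Taking $\varphi=1-e^{-h}$ with $0\le h\in C_c(\R^d)$ shows that their Laplace functionals converge. Hence they converge in distribution to a process $\Xi_\cP$, whose law is invariant and independent of $\Lambda$ and of the sequence. We define
\[
F_\cP(\xi)=V(\cP,1_{\fZ_\xi}).
\]
By stationarity, $\Xi_\cP$ almost surely avoids $\partial\fZ_\xi$. So $F_\cP(\xi)$ is the probability that $\Xi_\cP$ avoids $\fZ_\xi$. We verify next that this is the function in Theorem \ref{main}. \qed

\subsection{Proof of Theorem \ref{main}}
Let $Z_v=\fZ_\xi D(v)^{-1}$. The event in \eqref{maineq} agrees with the event $\cP\cap(x+sq+Z_v)=\emptyset$, unless an endpoint of the axis of this cylinder lies within $\rho$ of $\cP$. For each $v$, the exception has probability $O(\rho^d)$ in $q$, by uniform discreteness. So \eqref{maineq} holds along every admissible sequence. This is equivalent to the stated uniformity.

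In case (b), $V(\cP,\varphi)$ is a measurable function of $\cP$. It is translation invariant, because constant sequences $x_j$ are admissible. By ergodicity it is almost surely constant. Countably many $\varphi$ determine the law of $\Xi_\cP$, so this law and $F_\cP$ are not random.

It remains to prove \eqref{bounds} and the Lipschitz property. We use the second moment method, which was applied to random lattices in \cite{AM}; see \cite{RSW} for second moments of cut-and-project sets. Since the limit is independent of the initial data, we may take $x=0$ and $s=MR$ with $M$ large, and let $(q,v)$ be uniform in $[0,1]^d\times\Sph$. Put $\varsigma=\vol\fZ_\xi$ and $Y=\#(\cP\cap(sq+Z_v))$.

Each $p\in\cP$ is counted with probability at most $s^{-d}\varsigma$. Outside an $O(R)$-neighbourhood of the boundary of $[0,s]^d$, this probability is exactly $s^{-d}\varsigma$ inside the cube and zero outside it. Thus
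\begin{equation}\label{m1}
\E Y=\bar n\varsigma+O(1/M)+o(1).
\end{equation}
The same argument applies to $\fZ_{\xi'}\setminus\fZ_\xi$. It gives $0\le F_\cP(\xi)-F_\cP(\xi')\le\bar\sigma(\xi'-\xi)$ for $0\le\xi<\xi'$. As $F_\cP(0)=1$, this also proves the lower bound in \eqref{bounds}.

Two points $p\ne p'$ are both counted with probability at most $s^{-d}\kappa(p'-p)$, where
\[
\kappa(x)=\int\vol\bigl(Z_v\cap(Z_v+x)\bigr)\,dv.
\]
The function $\kappa$ is radial and non-increasing in $|x|$, with integral $\varsigma^2$. It is supported in $|x|\ll R$ and satisfies $\kappa(x)\ll R^{-1}|x|^{1-d}$. So the terms with $|p'-p|\le\eta R$ contribute $O(\eta)$ to $\sum_{p'\ne p}\kappa(p'-p)$. For the other terms we use partial summation and the estimate
\[
\#(\cP\cap(p+\cB_r^d))=\bar n\vol\cB_r^d+o(R^d),
\]
which is uniform for $|p|,r\ll R$ because $\cP$ has a density. For fixed $M$ this gives $\sum_{p'\ne p}\kappa(p'-p)=\bar n\varsigma^2+o(1)$, uniformly for $p$ within $O(R)$ of the cube. Summing over these $p$, we get
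\begin{equation}\label{m2}
\E\,Y(Y-1)\le(\bar n\varsigma)^2+O(1/M)+o(1).
\end{equation}
The probability that $Y>0$ is at least $(\E Y)^2/\E Y^2$. Insert \eqref{m1} and \eqref{m2}, let $\rho\to0$, and then let $M\to\infty$. This yields $F_\cP(\xi)\le(1+\bar n\varsigma)^{-1}$, and $\bar n\varsigma=\bar\sigma\xi$. \qed

\subsection{Proof of Theorem \ref{wm}}
Translate $\cP$ by an independent uniform element of $[0,1)^d$. This gives an ergodic $\R^d$-stationary process as in case (b), and the translation affects neither goodness nor the limit. The process has the torus $\R^d/\Z^d$ as a factor. Its relative square over the torus is the suspension of the square of the original $\Z^d$-system, which is ergodic. So the process is a weakly mixing extension of the torus.

The factor $\cZ$ is distal and contains the torus, and hence equals it. For $l>2$, the function $B_\cP$ associated with $A^{(l)}$ therefore takes the value $\bar n$ at every point of the translated lattice. By \eqref{formula}, $F_\cP(\xi)$ is the limit for the constant weight $\bar n$ on that lattice. Proposition \ref{equi} with $G=\ASL(d,\R)$ gives the stated integral. \qed

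\end{document}
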